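\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\cH{{\cal H}}
\def\eps{\epsilon}
\def\aff{{\rm aff}}
\def\diag{{\rm diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Finite Switching of Monotone Piecewise Affine Systems,\\
and Nash Flows over Time with Infinitely Many Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A trajectory of a piecewise defined dynamical system is called Zeno if it changes mode infinitely often in finite time. Such trajectories are known not to exist for continuous piecewise affine systems. For passive linear complementarity systems, whose velocities may jump, an accumulation of switches has in general been excluded only immediately after a given time. In this paper we exclude it altogether. More generally, we consider any inclusion $\dot x\in F(x)-R(x)M(x)$ in which $M$ is monotone with a piecewise polyhedral graph, $F$ and $R$ are analytic, and $R$ is symmetric positive definite. We show that its trajectories are piecewise analytic, and that the number of switches per unit time is uniformly bounded on compact sets. No nondegeneracy is assumed. The proof carries to continuous time a finite convergence argument for active set methods, in which an error bound prevents any return to an abandoned face. We also show that the symmetry of $R$ is indispensable, and we realize the counterexample in a fluid queuing network. This gives a Nash flow over time with six nodes, integer data, constant inflow and infinitely many phases in a bounded interval, and so answers negatively the question of whether such equilibria always have finitely many phases.
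\end{abstract}

\noindent{\bf Keywords}: Zeno behavior, linear complementarity system, monotone operator, error bound, finite convergence, Nash flow over time

\medskip
\noindent{\bf AMS subject classifications}: 34A36, 34A60, 47H05, 90B20, 90C33, 93C30

\section{Introduction}

Many nonsmooth dynamical systems are solved in the manner of an active set method. One identifies the current mode, follows a smooth equation until that mode ceases to be valid, and repeats. This procedure covers a bounded time interval in finitely many steps only if the switching times do not accumulate. An accumulation is known as {\it Zeno behavior}.

In this paper we study this question for the system
\begin{equation}\label{sys}
\dot x(t)=F(x(t))-R(x(t))\,y(t),\qquad y(t)\in M(x(t)),
\end{equation}
whose state stays in a compact set $\Omega\subset\RR^n$. The data are subject to the following assumption.

\begin{assumption}\label{ass}
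The graph of $M$ is a union of finitely many nonempty convex polyhedra $P_1,\ldots,P_m\subseteq\RR^n\times\RR^n$. It is monotone, that is, $\ip{y-y'}{x-x'}\ge0$ whenever $y\in M(x)$ and $y'\in M(x')$. The vector field $F$ and the symmetric matrix function $R$ are real analytic on a neighborhood of $\Omega$.
\end{assumption}

With $R$ positive definite, \eqref{sys} includes the subgradient flow of an $\ell_1$ regularized analytic loss, projected dynamical systems on polyhedra, and mechanical systems with polyhedral dry friction under constant normal loads. It also includes every continuous piecewise affine equation $\dot x=f(x)$: take $R=I$, $F(x)=Lx$ and $M(x)=Lx-f(x)$ with $L$ large. Our main example is the linear complementarity system (LCS)
\begin{equation}\label{lcs}
\dot x=Ax+Bz+f(t),\qquad 0\le z\ \perp\ w:=Cx+Dz+g(t)\ge0.
\end{equation}
We call it {\it passive} if there is a symmetric positive definite matrix $K$ such that
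\begin{equation}\label{passive}
x^TK(Ax+Bz)\le z^T(Cx+Dz),\qquad\forall x,z.
\end{equation}
Passive LCSs are the standard model of linear electrical circuits with ideal diodes (e.g., see \cite{BT,CHS,HCS}).

Zeno behavior is well understood when the velocity depends continuously on the state. Brunovsk\'y \cite{Bru} and Sussmann \cite{Sus} bounded the number of switches for continuous piecewise analytic vector fields. Non-Zenoness was proved for LCSs in which $D$ is a P-matrix \cite{SP}, conewise linear systems \cite{CPS}, strongly regular differential variational systems \cite{PS}, and continuous piecewise affine systems \cite{TC,Shen}. For discontinuous velocities there are results for special classes, such as bimodal systems \cite{Cam,TC2} and certain systems with box constraints \cite{HP}. For passive LCSs, \c{C}aml{\i}bel, Heemels and Schumacher \cite{CHS,CS,HCS} showed that a solution stays in one mode for a short while {\it after} each time. Whether switches can accumulate {\it before} a given time, as they do for a bouncing ball, has to our knowledge remained open. Time reversal does not help, since distinct solutions can merge.

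We show that no such accumulation occurs, either for \eqref{sys} with $R$ positive definite (Theorem \ref{main}) or for a passive LCS with analytic inputs (Theorem \ref{thm-lcs}). Moreover, a single bound on the number of switches holds for all solutions in a given compact set and time interval. We require neither strict complementarity nor uniqueness of the multipliers.

Our argument is modeled on the one by which Lu and Chen \cite{LC} proved finite convergence of their generalized conjugate gradient methods for $\ell_1$ regularized convex quadratic programming. Following Dost\'al and Sch\"oberl \cite{DS}, they compare the sizes of two parts of the minimum-norm subgradient before leaving a face. An error bound then shows that the resulting decrease exceeds all that could still be gained on that face, so the face never recurs. System \eqref{sys} has no objective function, its modes do recur, and its velocity jumps can be arbitrarily small. We therefore work at the scale of the differences between the modes currently in use. By comparing these differences with certain components of the velocity, we construct an energy for each mode. An error bound shows that a large jump loses more energy than can be recovered afterwards. Hence some modes are abandoned, and an induction on the number of modes applies.

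The argument needs $R$ to be symmetric, and examining its failure for nonsymmetric $R$ settles a second question. Koch and Skutella \cite{KS} construct Nash flows over time, the dynamic equilibria of the fluid queuing model of traffic, one linear phase after another. Cominetti, Correa and Larr\'e \cite{CCL} proved existence by continuing this construction past possible accumulation points. For constant inflow, Cominetti, Correa and Olver \cite{CCO} showed that a steady state is reached in finite time if the network capacity is not exceeded, and that the number of phases can be exponential. Olver, Sering and Vargas Koch \cite{OSV} proved uniqueness and continuity of the equilibrium. These works leave open whether the number of phases is always finite. We show that it is not (Theorem \ref{thm-nash}).

The remaining sections are arranged in the following way. Section \ref{sec-eb} derives an error bound that holds at every switch. Section \ref{sec-main} proves the finite switching theorem, and Section \ref{sec-lcs} applies it to complementarity systems. Section \ref{sec-nash} treats Nash flows over time, and Section \ref{sec-end} contains some final comments.

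\subsection{Notation and terminology}

All norms are Euclidean. A {\it solution} of \eqref{sys} on a bounded open interval $I$ consists of a locally absolutely continuous $x:I\to\Omega$ and a measurable $y$ that satisfy \eqref{sys} almost everywhere (a.e.). The indices $1,\ldots,m$ are called {\it modes}. Given a solution, we set
\[
T_i=\{t\in I:(x(t),y(t))\in P_i\}.
\]
The solution {\it uses only} the set of modes $J$ if $\bigcup_{i\in J}T_i$ has full measure in $I$.

Let $X_i$ be the projection of $P_i$ onto the $x$-space. It is a closed polyhedron, so $x(t)\in\bigcup_iX_i$ for every $t\in I$. Let $\cH$ be the finite family of the affine hulls of all nonempty intersections of the sets $X_i$. For $x\in\bigcup_iX_i$, define
\[
H(x)=\aff\Big(\bigcap\{X_i:x\in X_i\}\Big)\in\cH.
\]
For an affine subspace $H$, we write $H^\perp$ for its normal space and $\Pi_H$ for the orthogonal projector onto $H^\perp$. We call $H\in\cH$ {\it regular} if $R(x)$ is positive definite on $H^\perp$ for all $x\in\Omega$. By compactness, there is $\mu>0$ such that
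\begin{equation}\label{mu}
d^TR(x)d\ge\mu\|d\|^2\qquad\mbox{for all } x\in\Omega,\ \mbox{all regular } H \mbox{ and all } d\in H^\perp.
\end{equation}
A mode $i$ is regular if $\aff X_i$ is regular. A solution is regular if $x$ meets only regular members of $\cH$, in which case it uses only regular modes. If $R$ is positive definite on $\Omega$, every solution is regular. Singular $R$ will be needed only for the input $g$ in \eqref{lcs}.

To {\it split} an open interval is to delete finitely many of its points. The words {\it boundedly many} refer to a bound that may depend on the data and on prescribed tolerances, but not on the trajectory. Finally, a continuous map $p:I\to\RR^d$ is {\it $\eps$-straight} if either $p\equiv0$, or $p$ never vanishes and there is a unit vector $e$, called its direction, such that
\[
\big\|\,p(t)/\|p(t)\|-e\,\big\|\le\eps,\qquad\forall t\in I.
\]

\section{Error bound results}\label{sec-eb}

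In this section we bound the size of a jump of $y$ by the decrease of a quadratic function. We will twice use the fact that two absolutely continuous functions that agree on a measurable set have equal derivatives a.e.\ on that set. We begin with the individual modes.

\begin{lemma}\label{lem-mode}
Under Assumption \ref{ass}, the following are true.
\begin{itemize}
\item[(i)] If $(\bar x,y)\in P_i$ and $(\bar x,y')\in P_j$, then $\ip{y-y'}{x-\bar x}\ge0$ for all $x\in X_i$. Moreover, $y-y'\in H(\bar x)^\perp$.
\item[(ii)] For each regular mode $i$ there is a map $y_i$, analytic near $\Omega$, such that every solution satisfies $y(t)=y_i(x(t))$ a.e.\ on $T_i$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $(x,w)\in P_i$ and $0<\lambda\le1$. The point $(\bar x+\lambda(x-\bar x),\,y+\lambda(w-y))$ lies in $P_i$. Comparing it with $(\bar x,y')$ by monotonicity gives $\ip{y-y'+\lambda(w-y)}{x-\bar x}\ge0$. The first assertion follows as $\lambda\to0$. Exchanging $i$ and $j$, we see that equality holds on $X_i\cap X_j$, and hence on $H(\bar x)$.

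(ii) Let $\Lambda$ and $V$ be the linear subspaces parallel to $\aff P_i$ and $\aff X_i$. Every element of $\Lambda$ is a multiple of a difference of two points of $P_i$, so $\ip ab\ge0$ for all $(a,b)\in\Lambda$. If $(0,b')\in\Lambda$, then $\ip{a}{b+\lambda b'}\ge0$ for all $(a,b)\in\Lambda$ and $\lambda\in\RR$, whence $b'\in V^\perp$. Thus there is an affine map $a_i$ such that $y-a_i(x)\in V^\perp$ for all $(x,y)\in P_i$.

If $V^\perp=\{0\}$, take $y_i=a_i$. Otherwise, let the columns of $Z$ form a basis of $V^\perp$. Since $Z^Tx(t)$ is constant on $T_i$, we have $Z^T(F-Ry)=Z^T\dot x=0$ a.e.\ on $T_i$. By regularity, $Z^TRZ$ is invertible near $\Omega$. Hence the assertion holds with
\[
y_i=a_i+Z(Z^TRZ)^{-1}Z^T(F-Ra_i).\qedhere
\]
\end{proof}

For a regular mode $i$ we put $v_i=F-Ry_i$, so that $\dot x=v_i(x)$ a.e.\ on $T_i$. In particular, the states of all regular solutions have a common Lipschitz constant.

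Suppose that a regular solution uses only a set $J$ of regular modes. Let $J(t)$ be the set of $i\in J$ for which $T_i$ has positive measure in every neighborhood of $t$. Define $J^+(t)\subseteq J(t)$ in the same way with right neighborhoods. Both sets are nonempty. The next result is a version of the minimal section principle for monotone evolutions \cite{Bre}. It holds at every time, including a possible accumulation point of switches.

\begin{theorem}\label{thm-eb}
In the above setting, let $t\in I$, $\bar x=x(t)$, $\bar y_i=y_i(\bar x)$ and $q(y)=\frac12y^TR(\bar x)y-F(\bar x)^Ty$. Then for all $i\in J(t)$ and $j\in J^+(t)$,
\begin{equation}\label{eb}
\bar y_i-\bar y_j\in H(\bar x)^\perp,\qquad \frac\mu2\|\bar y_i-\bar y_j\|^2\le q(\bar y_i)-q(\bar y_j).
\end{equation}
\end{theorem}

\begin{proof}
Since $P_i$ is closed, Lemma \ref{lem-mode} (ii) gives $(\bar x,\bar y_i)\in P_i$ for $i\in J(t)$. Let $Y$ be the convex hull of $\{\bar y_i:i\in J(t)\}$. By Lemma \ref{lem-mode} (i), $Y-Y\subseteq H(\bar x)^\perp$, which proves the first relation. Let $y^*$ minimize $q$ over $Y$. Then
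\begin{equation}\label{opt}
\ip{\bar y_i-y^*}{F(\bar x)-R(\bar x)y^*}\le0,\qquad\forall i\in J(t).
\end{equation}
This and \eqref{mu} yield $q(\bar y_i)-q(y^*)\ge\frac\mu2\|\bar y_i-y^*\|^2$. It thus remains to show that $\bar y_j=y^*$ for $j\in J^+(t)$.

Consider the Lipschitz function
\[
h(s)=\max_{i\in J(t)}\ip{\bar y_i-y^*}{x(s)-\bar x}.
\]
We have $h(t)=0$, and $h\ge0$ because $y^*\in Y$. If $i\in J(t)$ and $s\in T_i$, the maximum is attained at $i$ by Lemma \ref{lem-mode} (i). Therefore
\[
\dot h(s)=\ip{\bar y_i-y^*}{v_i(x(s))}\qquad\mbox{a.e.\ on } T_i.
\]
The right side is zero if $\bar y_i=y^*$. Otherwise it is negative for $s$ near $t$, since \eqref{opt} and \eqref{mu} give $\ip{\bar y_i-y^*}{v_i(\bar x)}\le-\mu\|\bar y_i-y^*\|^2$. The sets $T_i$ with $i\in J(t)$ cover a neighborhood of $t$ up to a null set. Hence $h$ is nonincreasing near $t$, and so it vanishes on a right neighborhood of $t$. In that neighborhood $T_i$ must be null whenever $\bar y_i\ne y^*$, as required.
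\end{proof}

\section{Finite switching for system \eqref{sys}}\label{sec-main}

The decrease in \eqref{eb} may be arbitrarily small, and $q$ changes with time. In this section we first develop a tool that freezes the relevant quantities up to a common scale factor. We then use it to show that modes are abandoned.

\subsection{Directions of analytic maps along perturbed trajectories}

We start with an elementary statement of Rolle type, in the spirit of \cite{KY}. Its proof uses the inequality
\begin{equation}\label{unit}
\big\|\,a/\|a\|-b/\|b\|\,\big\|\le2\|a-b\|/\|a\|,\qquad\forall a,b\ne0.
\end{equation}

\begin{lemma}\label{lem-rolle}
Let $p:I\to\RR^d$ be locally absolutely continuous, $e$ a unit vector and $0<\eps\le1/2$. Suppose that $\|\dot p-\rho e\|\le\eps\rho$ a.e.\ for some positive function $\rho$. Then $I$ can be split into at most $2\lceil2/\eps\rceil$ intervals on each of which $p$ is $5\eps$-straight.
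\end{lemma}

\begin{proof}
Write $p=se+w$ with $w\perp e$. Then $\dot s\ge\rho/2>0$ and $\|\dot w\|\le2\eps\dot s$ a.e. Split $I$ at the zero of $s$, if there is one, and consider one of the resulting intervals. The function $w$ has a limit $w_0$ at the end where $|s|$ is smaller, and
\[
\|w(t)-w_0\|\le2\eps|s(t)|\le2\eps\|p(t)\|.
\]
By \eqref{unit}, the normalizations of $p(t)$ and $s(t)e+w_0$ differ by at most $4\eps$. The latter normalization is constant or moves monotonically along a circular arc of length at most $\pi/2$. It suffices to divide this arc into $\lceil2/\eps\rceil$ equal parts.
\end{proof}

The next lemma uses the stabilization of a chain of Lie derivatives, a classical device for bounding numbers of switches (see \cite{Bru,Sus}). What matters here is that the perturbation of the trajectory is merely measurable.

\begin{lemma}\label{lem-str}
Let the vector field $v$ and the $\RR^d$-valued map $\phi$ be analytic near $\Omega$, and let $L\ge0$ and $\eps>0$. Suppose that $I$ has length at most one and that $x:I\to\Omega$ is locally absolutely continuous with
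\begin{equation}\label{pert}
\|\dot x-v(x)\|\le L\|\phi(x)\|\qquad\mbox{a.e.}
\end{equation}
Then $I$ can be split into boundedly many intervals on each of which $\phi(x(\cdot))$ is $\eps$-straight.
\end{lemma}

\begin{proof}
Let $\phi_0=\phi$ and $\phi_{k+1}=\phi_k'v$, where $\phi_k'$ is the Jacobian of $\phi_k$. The ring of analytic germs at a point is Noetherian. Hence each point of $\Omega$ has a neighborhood on which $\phi_{r+1}=\sum_{k\le r}A_k\phi_k$ for some $r$ and some analytic matrices $A_k$. Differentiation along $v$ gives a relation of this form, on the same neighborhood, for every larger $r$. By compactness, there is a single $r$ such that $\|\phi_{r+1}\|$ is at most a constant times $\|(\phi_0,\ldots,\phi_r)\|$ on $\Omega$.

Put $p_k(t)=(\phi_0,\ldots,\phi_k)(x(t))$. By \eqref{pert}, the derivative of $\phi_k(x(t))$ differs from $\phi_{k+1}(x(t))$ by at most a constant times $\|p_0(t)\|$. Thus there is $c>0$, independent of $x$, such that a.e.
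\begin{equation}\label{chain}
\|\dot p_r\|\le c\|p_r\|,\qquad\quad \|\dot p_k-(0,\ldots,0,\phi_{k+1}(x))\|\le c\|p_k\|,\quad 0\le k<r.
\end{equation}
We prove by downward induction on $k$ that the conclusion holds for $p_k$ and every $\eps>0$. The case $k=0$ is the lemma.

By \eqref{chain} and Gronwall's inequality, $p_r$ vanishes either everywhere or nowhere. In the latter case $p_r/\|p_r\|$ is $c$-Lipschitz. This settles the case $k=r$.

Now let $k<r$ and let $\delta>0$ be small. By the induction hypothesis, we may work on an interval where $p_{k+1}=(p_k,\phi_{k+1}(x))$ is $\delta^2$-straight. If $p_{k+1}\equiv0$, then $p_k\equiv0$. Otherwise, let $(a,b)$ be its direction and $\rho=\|p_{k+1}\|$.

Case 1): $\|a\|\ge\delta$. Since $\|p_k/\rho-a\|\le\delta^2$, the map $p_k$ never vanishes, and it is $2\delta$-straight by \eqref{unit}.

Case 2): $\|a\|<\delta$. Then $\|p_k\|\le2\delta\rho$ and $\|\phi_{k+1}(x)-\rho b/\|b\|\,\|\le2\delta\rho$. With $e=(0,\ldots,0,b/\|b\|)$, it follows from \eqref{chain} that $\|\dot p_k-\rho e\|\le2(1+c)\delta\rho$ a.e. By Lemma \ref{lem-rolle}, $p_k$ is $10(1+c)\delta$-straight on each of boundedly many subintervals.

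Taking $\delta$ sufficiently small completes the induction.
\end{proof}

\subsection{Elimination of modes}

We now establish the key step.

\begin{lemma}\label{lem-elim}
Let $J$ be a set of $k\ge2$ regular modes. Consider a regular solution that uses only $J$ on an interval $I$ of length at most one. Then $I$ can be split into boundedly many intervals, on each of which either $y=y_i(x)$ a.e.\ for a single $i\in J$, or the solution uses only a proper subset of $J$.
\end{lemma}

\begin{proof}
Fix $i_0\in J$ and define the analytic maps
\[
v=v_{i_0},\qquad d_i=y_i-y_{i_0},\qquad \Delta=(y_i-y_j)_{i,j\in J}.
\]
Below they are evaluated along $x(\cdot)$. Since $v_i=v-Rd_i$, we have
\begin{equation}\label{dev}
\|\dot x-v\|\le L\|\Delta\|\quad\mbox{a.e.},\qquad\mbox{where } L=\max_\Omega\|R\|.
\end{equation}
Hence Lemma \ref{lem-str} applies to every analytic map that contains $\Delta$ as a block. We first apply it to $\Delta$ itself. On an interval where $\Delta\equiv0$ we have $y=y_{i_0}(x)$ a.e. We may therefore assume that $\Delta$ never vanishes. After each splitting, we again write $I$ for the subinterval under consideration.

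\smallskip
{\it Step 1: comparing the normal velocities with $\Delta$.} Let $\delta=1/(8(L+1))$. After splitting, $(\Delta,\Pi_Hv)$ is $\delta$-straight for every $H\in\cH$. Fix $H$, and let $(a,b)$ be the direction and $\rho$ the norm of this map. If $\|a\|\le2\delta$, then $\|\Delta\|\le3\delta\rho$, and \eqref{dev} gives
\[
\ip{b}{\Pi_H\dot x}\ \ge\ (\|b\|^2-\delta-3L\delta)\rho\ \ge\ \Big(\frac{15}{16}-\frac38\Big)\rho\ >\ 0\qquad\mbox{a.e.}
\]
The function $\ip{b}{\Pi_H\,\cdot}$ is constant on $H$. Thus $x$ meets $H$ at most once, and we split at that time. If $\|a\|>2\delta$, then $\|\Delta\|\ge\delta\rho\ge\delta\|\Pi_Hv\|$ throughout $I$.

After this has been done for all $H$, the inequality $\|\Pi_Hv\|\le\|\Delta\|/\delta$ holds throughout $I$ for every $H$ that $x$ meets on $I$. Let $\Pi$ be the orthogonal projector onto the sum of the normal spaces of these $H$. The seminorms $\|\Pi\,\cdot\|$ and $\sum_H\|\Pi_H\,\cdot\|$, with the sum over the same $H$, have the same kernel and so are equivalent. Since $\cH$ has finitely many subfamilies, there is a constant $L_1$, independent of the solution, such that
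\begin{equation}\label{normal}
\|\Pi v\|\le L_1\|\Delta\|\quad\mbox{on } I,\qquad\quad H(x(t))^\perp\subseteq{\rm Range}(\Pi),\quad\forall t\in I.
\end{equation}

{\it Step 2: normalized energies.} For $i\in J$, define on $I$ the functions
\[
D_i=\frac{d_i}{\|\Delta\|},\qquad E_i=\frac{\frac12d_i^TRd_i-\ip{\Pi v}{d_i}}{\|\Delta\|^2}.
\]
In the notation of Theorem \ref{thm-eb}, $q(\bar y_i)-q(\bar y_{i_0})=\frac12d_i^TRd_i-\ip{v}{d_i}$ at time $t$. If $i\in J(t)$ and $j\in J^+(t)$, then $d_i-d_j\in{\rm Range}(\Pi)$ at that time by \eqref{eb} and \eqref{normal}, so $\ip{v}{d_i-d_j}=\ip{\Pi v}{d_i-d_j}$. Thus \eqref{eb} becomes
\begin{equation}\label{drop}
E_i(t)-E_j(t)\ge\frac\mu2\|D_i(t)-D_j(t)\|^2,\qquad\forall i\in J(t),\ j\in J^+(t).
\end{equation}

Let $\gamma=\min\{1/(4k^2),\,\mu/(32k^5)\}$. By \eqref{normal}, the normalization of $(\Delta,\Pi v)$ lies in the compact set of unit vectors $(a,b)$ with $\|a\|\ge1/(1+L_1)$. The quantities $D_i$ and $E_i$ are uniformly continuous functions of this unit vector and of $x\in\Omega$. There are finitely many possibilities for $\Pi$, and the Lipschitz constant of $x$ is uniformly bounded. Applying Lemma \ref{lem-str} to $(\Delta,\Pi v)$ and splitting into boundedly many short intervals, we may thus assume that
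\begin{equation}\label{frozen}
\|D_i(t)-D_i(s)\|\le\gamma,\qquad|E_i(t)-E_i(s)|\le\gamma,\qquad\forall s,t\in I,\ i\in J.
\end{equation}

{\it Step 3: a large jump cannot be undone.} Fix $s\in I$. Since $\sum_{i,j}\|D_i(s)-D_j(s)\|^2=1$, two of the $k$ points $D_i(s)$ are at distance at least $1/k$. Project all $k$ points onto the line through these two. Some consecutive projections are at distance at least $1/k^2$. This gap partitions $J$ into nonempty sets $J_1$ and $J_2$, and by \eqref{frozen},
\begin{equation}\label{gap}
\|D_i(t)-D_j(t)\|\ge1/(2k^2),\qquad\forall t\in I,\ i\in J_1,\ j\in J_2.
\end{equation}
Form a directed graph on $J$ with an arc $i\to j$ whenever $i\in J(t)$ and $j\in J^+(t)$ for some $t\in I$. By \eqref{drop} and \eqref{frozen}, every arc satisfies $E_i(s)-E_j(s)\ge-2\gamma$. By \eqref{gap}, an arc from $J_1$ to $J_2$ satisfies $E_i(s)-E_j(s)\ge\mu/(8k^4)-2\gamma$.

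Suppose that the graph is strongly connected. Then some arc from $J_1$ to $J_2$ lies on a cycle with at most $k$ arcs. Summing along this cycle gives $0\ge\mu/(8k^4)-2k\gamma>0$, which is impossible. Hence there is a nonempty proper subset $J'$ of $J$ that no arc leaves.

The set $S=\{t\in I:J(t)\cap J'\ne\emptyset\}$ is closed in $I$. If $t\in S$, then $J^+(t)\subseteq J'$, and so $S$ contains a right neighborhood of $t$. These two properties imply that $S$ contains, with any of its points, all later points of $I$. On the interval $I\setminus S$ the solution uses only $J\setminus J'$. By the Lebesgue density theorem, $i\in J^+(t)$ for almost every $t\in T_i$ and each $i\in J$. Hence on the interior of $S$ the solution uses only $J'$. At most one further splitting therefore completes the proof.
\end{proof}

\subsection{The finite switching theorem}

Our first main result now follows by induction.

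\begin{theorem}\label{main}
Suppose that Assumption \ref{ass} holds, and let $\Psi$ be a finite set of real functions that are analytic near $\Omega\times\RR^n$. There is a number ${\cal N}$ such that, for every regular solution of \eqref{sys} on an interval $I$ of length $T$, one can split $I$ into at most ${\cal N}\lceil T\rceil$ intervals on each of which, after $y$ is changed on a null set,
\begin{itemize}
\item[(i)] $x$ and $y$ are analytic;
\item[(ii)] $(x,y)$ stays in a single polyhedron $P_i$, and $\psi(x,y)$ has a constant sign in $\{-1,0,1\}$ for each $\psi\in\Psi$.
\end{itemize}
If $R$ is positive definite on $\Omega$, this applies to every solution.
\end{theorem}

\begin{proof}
(i) We may assume $T\le1$. Starting with the set of all regular modes, we apply Lemma \ref{lem-elim} recursively. The recursion has depth less than $m$, and a solution that uses only $\{i\}$ satisfies $y=y_i(x)$ a.e. We obtain boundedly many intervals, on each of which $y=y_i(x)$ a.e.\ for one regular mode $i$. There $x$ solves the analytic equation $\dot x=v_i(x)$, so $x$ and $y_i(x)$ are analytic.

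(ii) Add to $\Psi$ the affine functions that define $P_1,\ldots,P_m$. On each interval from (i) and for each $\psi\in\Psi$, apply Lemma \ref{lem-str} with $v=v_i$, $L=0$ and $\phi=\psi(\cdot,y_i(\cdot))$. A straight scalar function has a constant sign. Hence, after boundedly many splittings, all the signs are constant, and so is the set of polyhedra that contain $(x(t),y(t))$. This set is nonempty by \eqref{sys}.
\end{proof}

{\bf Remark 1:} Take $F=-\nabla f$, $R=I$ and $M=\tau\partial\|\cdot\|_1$ with $\tau\ge0$. It follows that, for analytic $f$, a bounded subgradient trajectory of $f+\tau\|\cdot\|_1$ changes its sign pattern boundedly many times per unit time. Convexity of $f$ is not needed.

\section{Complementarity systems}\label{sec-lcs}

In this section we specialize Theorem \ref{main} to two classes of systems. By a solution we again mean an absolutely continuous $x$ and a measurable $z$ that satisfy the system a.e. We first treat the passive LCS.

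\begin{theorem}\label{thm-lcs}
Suppose that \eqref{lcs} is passive and that $f$ and $g$ are analytic near $[0,T]$. For each $r>0$ there is a number ${\cal N}$ such that, for every solution with $\|x(t)\|\le r$ on $[0,T]$, one can split $(0,T)$ into at most ${\cal N}$ intervals on each of which the following are true.
\begin{itemize}
\item[(i)] The state $x$ is analytic. There is a fixed index set $\alpha$ such that, at every time, \eqref{lcs} is satisfied by a multiplier with $z_i=0$ for $i\notin\alpha$ and $w_i=0$ for $i\in\alpha$.
\item[(ii)] If $\ker B\cap\ker(D+D^T)=\{0\}$, then, after a change on a null set, $z$ and $w$ are analytic and each of their components has a constant sign.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Write $g(t)=g(0)+Gc(t)$, where the columns of $G$ form a basis of the span of $\{g(t)-g(0):t\in[0,T]\}$. Then $c$ is analytic, and $\kappa^Tc(\cdot)$ is nonconstant for every $\kappa\ne0$. If $g$ is constant, the block $c$ is absent. Take $\xi=(x,c,t)$ as the state and define
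\[
M(\xi)=\big\{(-K(Ax+Bz),\,-G^Tz,\,0):\ 0\le z\perp Cx+Dz+g(0)+Gc\ge0\big\}.
\]
Each index set $\alpha$ contributes one polyhedron $P_\alpha$ to the graph of $M$, and we discard the empty ones. Consider two points of the graph, and mark the differences of their data by hats. By \eqref{passive} and complementarity,
\[
\ip{\hat y}{\hat\xi}=-\hat x^TK(A\hat x+B\hat z)-\hat z^TG\hat c\ \ge\ -\hat z^T(C\hat x+D\hat z+G\hat c)=-\hat z^T\hat w\ \ge\ 0.
\]
Thus $M$ is monotone. Each solution under consideration gives a solution $\xi(t)=(x(t),c(t),t)$ of \eqref{sys} in a fixed compact set, with
\[
F(\xi)=(f(t),\dot c(t),1),\qquad R=\diag(K^{-1},0,0).
\]

Every $H\in\cH$ is invariant under translation of the last coordinate. Hence, if $H$ is not regular, $H^\perp$ contains a vector $(0,\kappa,0)$ with $\kappa\ne0$. Then $\xi(t)\in H$ forces $\kappa^Tc(t)$ to equal a constant determined by $H$. This happens only at finitely many times in $[0,T]$, which do not depend on the solution. Between these times the solution is regular, and Theorem \ref{main} gives (i).

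(ii) Suppose that two multipliers produce the same point $(\xi,y)$ of the graph. Their difference satisfies $B\hat z=0$ and $\hat z^TD\hat z=\hat z^T\hat w\le0$. By \eqref{passive}, $D+D^T$ is positive semidefinite, so $(D+D^T)\hat z=0$ and hence $\hat z=0$. A linear map that is injective on a convex set is injective on its affine hull. Therefore $z$ and $w$ are affine functions of $(\xi,y)$ on each $P_\alpha$. It suffices to include the components of these functions in $\Psi$.
\end{proof}

{\bf Remark 2:} A condition like the one in (ii) is needed for any statement about a given multiplier. For example, two ideal diodes in parallel may share their current in an arbitrary measurable way. Statement (i) needs no such condition.

\medskip
We next consider curved and moving constraints, namely the perturbed sweeping process
\begin{equation}\label{sweep}
\dot x=f(t,x)+\sum_{i=1}^pz_i\nabla_xg_i(t,x),\qquad0\le z\perp g(t,x)\ge0.
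\end{equation}

\begin{theorem}
Let $f$ and $g$ be analytic, and let $x$ solve \eqref{sweep} on $[0,T]$. Suppose that at each time the gradients $\nabla_xg_i(t,x(t))$ of the active constraints are linearly independent. Then $(0,T)$ can be split into finitely many intervals on each of which $x$ is analytic and the active set is constant.
\end{theorem}

\begin{proof}
By compactness it suffices to argue near one time $t_0\in[0,T]$. Let $g_1,\ldots,g_k$ be the constraints active at $t_0$. Complete them by linear functions of $x$ to local analytic coordinates $\xi=\Phi(t,x)$. Near $t_0$ the other constraints are inactive, and
\[
\dot\xi=\Phi_t+\Phi_xf+\Phi_x\Phi_x^T(z_1,\ldots,z_k,0,\ldots,0)^T.
\]
Thus $(\xi,t)$ solves \eqref{sys}, where $M$ is the normal cone map of $\{(\xi,t):\xi_1,\ldots,\xi_k\ge0\}$ and $R=\diag(\Phi_x\Phi_x^T,1)$ is positive definite. The conclusion follows from Theorem \ref{main} with $\Psi=\{\xi_1,\ldots,\xi_k\}$.
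\end{proof}

\section{Nash flows over time}\label{sec-nash}

In this section we show that Theorem \ref{main} fails without symmetry, and that the failure occurs in the fluid queuing model. The underlying system is
\begin{equation}\label{relay}
\dot z\in-R_0\,\partial\varphi(z),\qquad
R_0=\begin{pmatrix}1&1&1\\-1&1&1\\-1&-1&1\end{pmatrix},\qquad
\varphi(z)=\sum_{i=1}^3\max(\alpha_iz_i,-\beta_iz_i),
\end{equation}
with $\alpha=(12,6,16)$ and $\beta=(23,15,1)$. Here $\varphi$ is a weighted $\ell_1$ norm plus a linear function, and $R_0+R_0^T=2I$. Spiraling trajectories caused by nonsymmetric matrices are classical for oblique reflection in an orthant \cite{BE}. The new point is that \eqref{relay} can be embedded in a network.

We first recall the model. A directed graph has a source, a sink and a constant inflow rate $u$. Each arc $e$ has a capacity $\nu_e>0$ and a transit time $\tau_e>0$, and flow in excess of the capacity waits in a first-in first-out queue. The network is initially empty. In a {\it Nash flow over time}, almost every particle takes a quickest route. Let $\ell_v(\theta)$ be the earliest arrival time at node $v$ of the particle that leaves the source at time $\theta\ge0$. An arc $e=(v,w)$ is {\it active} if its slack $\ell_w-\ell_v-\tau_e$ is nonnegative, and it has a queue if the slack is positive. We use the following known facts.

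\begin{itemize}
\item[(a)] \cite{KS,CCL} A locally absolutely continuous function $\ell$ is the label function of a Nash flow over time if and only if $\ell(0)$ is the vector of $\tau$-distances from the source and the following {\it thin flow conditions} hold for a.e.\ $\theta$. One has $\ell'=1$ at the source. There is a static source--sink flow $(f_e)$ of value $u$ on the active arcs such that, at every other node $w$,
\[
\ell_w'=\min_{e=(v,w)\ {\rm active}}\rho_e,\qquad
\rho_e=\begin{cases}f_e/\nu_e&\mbox{if $e$ has a queue},\\ \max(\ell_v',f_e/\nu_e)&\mbox{otherwise},\end{cases}
\]
and the minimum is attained by every arc into $w$ with $f_e>0$.
\item[(b)] \cite{CCL,OSV} A function that satisfies these conditions on $[0,\theta^*]$ extends to one that satisfies them on $[0,\infty)$. Moreover, the label function is unique.
\end{itemize}
A {\it phase} is a maximal open interval on which $\ell$ is affine and the signs of all slacks are constant.

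Our network has nodes $0,1,\ldots,5$, source $0$, sink $5$ and inflow rate $u=N$. It consists of five {\it path arcs} $(k-1,k)$ and three {\it chords} $(i-1,i+2)$, with the following data.
\begin{center}
\begin{tabular}{|c||ccccc|ccc|}
\hline
arc&$(0,1)$&$(1,2)$&$(2,3)$&$(3,4)$&$(4,5)$&$(0,3)$&$(1,4)$&$(2,5)$\\
\hline
$\nu_e$&$N-23$&$N-38$&$N-39$&$N-16$&$N-1$&35&21&17\\
$\tau_e$&1&1&1&1&1&783&855&308\\
\hline
\end{tabular}
\end{center}

\begin{theorem}\label{thm-nash}
For every sufficiently large integer $N$, the following are true.
\begin{itemize}
\item[(i)] The label function of every Nash flow over time in the above network has infinitely many breakpoints, and hence infinitely many phases, in $[0,43N]$.
\item[(ii)] The same holds for all inflow rates, capacities and transit times sufficiently close to the given ones.
\end{itemize}
\end{theorem}

\begin{proof}
(i) We first rewrite the thin flow conditions. Let $q_k$ be the slack and $\nu_k$ the capacity of the $k$th path arc, and let $z_i$ be the slack of the $i$th chord. Then
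\[
q(0)=0,\qquad z(0)=(-780,-852,-305),\qquad z_i=z_i(0)+q_i+q_{i+1}+q_{i+2}.
\]
We use the time $t=\theta/N$ and put $\delta_k=N(\ell_k'-1)$. Thus $\delta_0=0$ and $\dot q_k=\delta_k-\delta_{k-1}$. Write the flow on the $i$th chord as $\beta_i+h_i$, and note that its capacity is $\alpha_i+\beta_i$. By flow conservation, the $k$th path arc carries $\nu_k-S_k$, where
\[
S=(h_1,\ h_1+h_2,\ h_1+h_2+h_3,\ h_2+h_3,\ h_3).
\]
We will have $q\ge0$ throughout. Given the signs of $q$ and $z$, the thin flow conditions hold if all flows are nonnegative and
\begin{equation}\label{thin}
\begin{array}{lll}
\delta_k=-(N/\nu_k)S_k&&\mbox{if } q_k>0,\\[2pt]
\delta_k=\delta_{k-1},&\delta_k>-(N/\nu_k)S_k&\mbox{if } q_k=0,\\[2pt]
h_i=\alpha_i+(\alpha_i+\beta_i)\delta_{i+2}/N&&\mbox{if } z_i>0,\\[2pt]
h_i=-\beta_i&&\mbox{if } z_i<0,\\[2pt]
\delta_{i+2}=\delta_{i-1},&-\beta_i<h_i<\alpha_i+(\alpha_i+\beta_i)\delta_{i+2}/N\quad&\mbox{if } z_i=0.
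\end{array}
\end{equation}
For each sign pattern, these are eight linear equations in $(\delta_1,\ldots,\delta_5,h_1,h_2,h_3)$ together with some strict inequalities.

We next solve the limiting system as $N\to\infty$. When $q>0$, it gives
\[
\dot q=(-h_1,-h_2,-h_3,h_1,h_2),\qquad\dot z=-R_0h,\qquad h\in\partial\varphi(z),
\]
which is \eqref{relay}. Table \ref{tab} lists the first seven phases of the limiting system. In phase 1 we have $q_4=q_5=0$, and in phase 2 we have $q_5=0$. In all other cases $q_k$ is positive inside the phase.

\begin{table}[ht]
\centering\small
\caption{The first seven phases in the limit $N\to\infty$}\label{tab}
\smallskip
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
phase&sign of $z$&$h$&$\dot q$&$\dot z$&length&final $z$\\
\hline
1&$(-,-,-)$&$(-23,-15,-1)$&$(23,15,1,0,0)$&$(39,16,1)$&$20$&$(0,-532,-285)$\\
2&$(+,-,-)$&$(12,-15,-1)$&$(-12,15,1,12,0)$&$(4,28,13)$&$19$&$(76,0,-38)$\\
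\hline
3&$(+,+,-)$&$(12,6,-1)$&$(-12,-6,1,12,6)$&$(-17,7,19)$&$2$&$(42,14,0)$\\
4&$(+,+,+)$&$(12,6,16)$&$(-12,-6,-16,12,6)$&$(-34,-10,2)$&$\frac{21}{17}$&$(0,\frac{28}{17},\frac{42}{17})$\\
5&$(0,+,+)$&$(-22,6,16)$&$(22,-6,-16,-22,6)$&$(0,-44,-32)$&$\frac7{187}$&$(0,0,\frac{14}{11})$\\
6&$(0,-,+)$&$(-1,-15,16)$&$(1,15,-16,-1,-15)$&$(0,-2,-32)$&$\frac7{176}$&$(0,-\frac7{88},0)$\\
7&$(+,-,-)$&$(12,-15,-1)$&$(-12,15,1,12,-15)$&$(4,28,-2)$&$\frac1{352}$&$(\frac1{88},0,-\frac1{176})$\\
\hline
\end{tabular}
\end{table}

Each of the seven limiting linear systems is nonsingular. Indeed, $h$ is prescribed, except that $h_1=-h_2-h_3$ in phases 5 and 6, and $h$ determines $\delta$. The strict inequalities in \eqref{thin} hold as well. They read $39>16$ and $39>1$ in phase 1, and $16>1$ in phase 2. In phases 5 and 6 they read $-23<h_1<12$, with $h_1=-22$ and $h_1=-1$. Each phase ends when exactly one nonzero component of $z$ reaches zero, and no positive $q_k$ reaches zero. At the end of phase 6 we have $t=42+5/16$, and every $q_k$ exceeds $19$. Finally, the value of $z$ at the end of phase 7 is $1/6688$ times its value at the end of phase 2.

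Now let $N$ be finite and large. The seven systems \eqref{thin} have unique solutions, which converge to those in the table as $N\to\infty$. Hence the strict inequalities persist and all flows are nonnegative. The zero entries of $\dot q$ and $\dot z$ in the table remain exactly zero, since they are imposed by equations in \eqref{thin}. It follows that phases 1--6 occur in the same order, with lengths and final states that converge to those listed. In particular, phase 6 ends exactly on the ray
\[
{\cal R}=\{(0,-\zeta,0):\zeta>0\},
\]
because $z_1$ stays zero in this phase and the phase ends when $z_3=0$.

For the same reason, as long as $q>0$, the sign patterns $7,3,4,5,6$ lead in this order from $(0,-1,0)$ to a point $(0,-\kappa_N,0)\in{\cal R}$. They take a time $\sigma_N$, and
\[
\kappa_N\to\frac1{6688},\qquad\sigma_N\to\frac{22+5/16}{532}\qquad\mbox{as } N\to\infty.
\]
The velocities depend only on the signs. Hence the same five patterns lead from $(0,-\zeta,0)$ to $(0,-\kappa_N\zeta,0)$ in time $\sigma_N\zeta$, for every $\zeta>0$. After phase 6, where $\zeta$ is close to $7/88$, we repeat this cycle indefinitely. For large $N$, the total duration $\sigma_N\zeta/(1-\kappa_N)$ of all repetitions is less than $1/100$, and $|\dot q_k|\le23$ during them. So $q$ does remain positive.

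We have constructed a Lipschitz function $\ell$ that satisfies the conditions in (a) on an interval $[0,\theta^*]$ with $\theta^*<43N$. Consecutive phases have different values of $\dot z$, so $\ell$ has infinitely many breakpoints. By (b), it agrees on $[0,\theta^*]$ with the label function of every Nash flow over time.

(ii) Fix such an $N$. The construction uses seven nonsingular linear systems for the derivatives of the labels and the flows, and finitely many strict inequalities. These inequalities concern the thin flow conditions, the order of the events in phases 1--6 and in one cycle, the relation $0<\kappa_N<1$, the positivity of $q$, and the bound on $\theta^*$. All quantities involved depend continuously on $(u,\nu,\tau)$. The construction therefore applies to all nearby data.
\end{proof}

{\bf Remark 3:} Phases 3--7 of Table \ref{tab}, repeated with the scale factor $1/6688$, form a Zeno solution of \eqref{relay}. Thus Theorem \ref{main} does not extend to matrices $R$ whose symmetric part is positive definite, even if $R$ is constant and $F=0$.

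\section{Concluding remarks}\label{sec-end}

We showed that monotone piecewise affine systems with a symmetric positive definite analytic matrix $R$, and passive LCSs with analytic inputs, switch only boundedly many times on compact sets and bounded time intervals. In exact arithmetic, their trajectories can therefore be traced mode by mode in finitely many steps. For Nash flows over time the opposite is true: on an open set of instances, the phase by phase construction never passes a certain finite time. An exact algorithm for these equilibria must accordingly use some description other than a list of phases.

The number ${\cal N}$ in Theorem \ref{main} is not explicit, since it depends on the Noetherian property and on angles between the subspaces in $\cH$. It would be interesting to determine its growth for passive LCSs, and to characterize the graphs on which every Nash flow over time has finitely many phases.

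\end{document}
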